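\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\Zs}{{}^*\mathbb Z}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Gal}{\operatorname{Gal}}

\swapnumbers
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{exa}[defi]{Example}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{rem}[defi]{Remark}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}

\title[Zilber--Pink for $Y(1)^n$ in positive characteristic]{The Zilber--Pink conjecture for products of modular curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of the Zilber--Pink conjecture for subvarieties of any dimension in $Y(1)^n$ over fields of positive characteristic: up to powers of Frobenius, only finitely many modular correspondences occur on optimal subvarieties. In the geometric form of the theorem the bound depends only on $n$ and the degree, and not on the characteristic. We deduce a non-density theorem and an exact finiteness criterion for curves.
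\end{abstract}

\maketitle

\section{Introduction}

A subvariety $V$ of a power $Y(1)^n$ of the $j$-line should meet special subvarieties in more than the expected dimension only for finitely many reasons. This is the Zilber--Pink conjecture. Over the complex numbers it is known for intersections on which no coordinate is constant \cite[\S7]{PT}, and it was recently proved for curves in $Y(1)^3$ \cite{Pap}.

In characteristic $p$ the literal statement is false, in two ways. Every element of $\Fb$ is a singular modulus, and every power of Frobenius is a modular correspondence. Each of these facts produces infinitely many maximal atypical subvarieties (see \ref{exa}). The problem is to decide whether they are the only sources of infinity.

We show that they are. For every subvariety $V$ of $Y(1)^n$ over an algebraically closed field of characteristic $p$ there is a number $N$ such that each maximal atypical subvariety is a component of the intersection of $V$ with equations
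\[
 x_i=c\quad(c\in\Fb),\qquad
 \Phi_\ell(x_i^{p^a},x_j)=0\quad(\ell\le N,\ a\ge 0),
\]
where $\Phi_\ell$ is the modular polynomial. The same holds for all optimal subvarieties in the sense of Habegger and Pila \cite{HP} (see \ref{thmZP} and \ref{corZP}). For the geometric version, in which arbitrary constants $c$ are allowed, one $N$ serves all varieties of given degree in all characteristics at once (see \ref{thmGeo}). Our bounds are not effective.

The proof runs roughly as follows. We take an ultraproduct of optimal subvarieties that carry isogenies of growing degree, and we remove all powers of Frobenius from their coordinates. In the limit these isogenies are no longer algebraic relations, but they leave a trace. If $p$ is fixed, the trace is a $p$-adic linear relation between Serre--Tate parameters. If $p$ tends to infinity, the ultraproduct has characteristic zero and the trace is an identity between Schwarzian derivatives. In both cases an inequality of Ax--Schanuel type shows that the limit point has larger transcendence degree than the subvarieties have dimension. In characteristic zero one would finish by taking a Zariski closure. Here the relevant equations involve unbounded powers of Frobenius, and we use a valuation argument to turn the excess transcendence degree into a larger subvariety, contradicting optimality.

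The parts of this problem treated before are of Andr\'e--Oort and Andr\'e--Pink--Zannier type. Edixhoven and Richard \cite{ER} prove a variant of the Andr\'e--Oort conjecture for $Y(1)^2$ modulo $p$ under the generalized Riemann hypothesis. Jiang \cite{Ji} describes the subvarieties of products of modular curves, and of GSpin Shimura varieties, with a dense set of positive-dimensional special subvarieties, and he proves Chai's Tate-linear conjecture in that setting. Our Lemma \ref{lemChar} is a relative of the latter result over a larger base field. Lam and Shankar \cite{LS} treat Hecke orbits of points with big monodromy.

For tori, the idea of allowing finitely many Frobenius families goes back to a conjecture of Bays (see \cite[\S6.4]{Ko2}), and the case of curves to Masser \cite{Ma}. Kowalski \cite{Ko2} proves a multiplicative Ax--Schanuel inequality in characteristic $p$ and applies it to $p$-adic limits of relations in an ultraproduct. Section 4 uses the same device, and Lemma \ref{lemAx} is a variant of the bounds in \cite[3.2]{Ko1} and \cite[2.2]{Ko2}, which adapt the method of Ax \cite{Ax}. The last section of \cite{Ko2}, which contains announcements and open problems, has subsections on a modular analogue of Masser's conjecture and on a version of Zilber--Pink for products. We have seen only the first part of that paper. Our applications, in particular Corollary \ref{corCurve}, may therefore overlap with what is announced there.

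Section 2 contains the basic definitions, and Section 3 sets up the ultraproduct. Sections 4 and 5 prove the transcendence inequality, for fixed and for growing $p$ respectively. Section 6 relates transcendence degree to dimension. The main theorems are proved in Section 7. Section 8 gives two applications in which the Frobenius families disappear altogether.

\section{Basic definitions}

We identify $Y(1)$ with $\A^1$. Two elements $a,b$ of a field are \emph{isogenous} if $\Phi_\ell(a,b)=0$ for some $\ell\ge1$. This means that the elliptic curves with these $j$-invariants are isogenous over the algebraic closure. Subvarieties are closed and irreducible.

Let $K$ be algebraically closed of characteristic $p>0$, and let $k$ be either $K$ or $\Fb$.

\begin{defi}\label{defDefect}
Let $W\subseteq\A^n_K$ be a subvariety with generic point $x=(x_1,\dots,x_n)$.
\begin{enumerate}
\item We write $m_k(W)$ for the number of isogeny classes among the $x_i$ that do not lie in $k$. The \emph{defect} of $W$ is $\delta_k(W):=m_k(W)-\dim W$.
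\item We say that $W$ has \emph{$k$-level at most $N$} if any two isogenous coordinates $x_i,x_j\notin k$ satisfy $\Phi_\ell(x_i^{p^a},x_j)=0$ for some $\ell\le N$ and $a\in\Z$.
\end{enumerate}
\end{defi}

Thus $m_K(W)$ is the dimension of the weakly special closure of $W$, and $m_{\Fb}(W)$ is the dimension of its special closure.

\begin{defi}
Let $V\subseteq\A^n_K$ be closed. A subvariety $W\subseteq V$ is \emph{$k$-optimal} if $\delta_k(W')>\delta_k(W)$ for every subvariety $W'$ with $W\subsetneq W'\subseteq V$. If $V$ is irreducible, $W$ is \emph{$k$-atypical} if $\delta_k(W)<n-\dim V$. Maximal $k$-atypical subvarieties are clearly $k$-optimal.
\end{defi}

\begin{exa}\label{exa}
Let $X\subseteq\A^2$ be a geometrically irreducible curve over $\F_p$ whose coordinates are non-constant and not isogenous. Every point of $X(\Fb)$ is maximal atypical in $X$. The curves
\[
 \{(u,v,u^{p^a},v^{p^a}) : (u,v)\in X\},\qquad a\ge0,
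\]
have defect $1$ and are maximal atypical in $X\times X$. This is the modular form of an example of Bays and Zilber for tori (see \cite[\S1.3]{Ko2}).
\end{exa}

\begin{lemma}\label{lemNorm}
Let $L$ be separably closed of characteristic $p$, and let $a,b\in L\setminus L^p$ be isogenous. Then there is an $\ell$ prime to $p$ such that $b$ is a simple root of $\Phi_\ell(a,Y)$. The corresponding elliptic curves are $\ell$-isogenous over $L$, and $L^p(a)=L^p(b)$.
\end{lemma}

\begin{proof}
Both elements are transcendental over $\F_p$, so the curves are ordinary with endomorphism ring $\Z$. Split the kernel of an isogeny into its connected part, its \'etale $p$-part and the rest. This shows that $\Phi_\ell(a^{p^c},b)=0$ for some $c\in\Z$ and some $\ell$ prime to $p$. Subgroups of order $\ell$ are \'etale, so each of $a^{p^c}$ and $b$ is separable over the field generated by the other. Since $L$ and $L^p$ are separably closed, $c>0$ would give $b\in L^p$ and $c<0$ would give $a\in L^p$. Hence $c=0$.

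Distinct cyclic subgroups of order $\ell$ have non-isomorphic quotients, because the endomorphism ring is $\Z$. So the root is simple. Finally $b$ is both separable and purely inseparable over $L^p(a)$, and conversely.
\end{proof}

\section{Ultraproducts of subvarieties}

Fix an ultrafilter on a set $I$. For $\iota\in I$ let $K_\iota$ be algebraically closed of characteristic $p_\iota>0$, and let $W_\iota\subseteq\A^n_{K_\iota}$ be a subvariety with generic point $x_\iota$. After shrinking $I$ and renumbering, we may assume that the following data do not depend on $\iota$:
\begin{itemize}
\item the dimension $w$ of $W_\iota$;
\item the set $\{1,\dots,r\}$ of coordinates that are not constant on $W_\iota$;
\item the partition of this set into isogeny classes, which we call \emph{blocks}.
\end{itemize}
Let $m=m_{K_\iota}(W_\iota)$ be the number of blocks.

\begin{defi}\label{defUltra}
Let $L_\iota$ be a separable closure of $K_\iota(W_\iota)$. Since $\bigcap_aL_\iota^{p_\iota^a}=K_\iota$, we can write
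\[
 x_{\iota,i}=y_{\iota,i}^{\,p_\iota^{s_{\iota,i}}},\qquad y_{\iota,i}\in L_\iota\setminus L_\iota^{p_\iota},\quad s_{\iota,i}\ge0\qquad(1\le i\le r).
\]
We denote ultraproducts by dropping $\iota$. This gives fields $K\subseteq L$, tuples $x$ and $y$, and elements $p$, $s_i$ of the ultrapower $\Zs$. On any ultraproduct of perfect fields of characteristics $p_\iota$, an element $s\in\Zs$ defines the automorphism $\sigma^s\colon u\mapsto u^{p^s}$. Thus $x_i=\sigma^{s_i}y_i$.

If $p$ is an ordinary prime, we speak of \emph{finite characteristic} and put $C:=\bigcap_{a\in\mathbb N}L^{p^a}$. Otherwise we speak of \emph{infinite characteristic} and put $C:=\sigma(L)$.
\end{defi}

\begin{rem}\label{remUltra}
\begin{enumerate}
\item In both cases $K\subseteq C$ and $y_i\notin C$.
\item In finite characteristic $L$ is separably closed, $[L:L^p]=p^w$, and $C$ is algebraically closed. In infinite characteristic $L$ is a field of characteristic zero.
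\item The field $L_\iota$ is generated by $y_\iota$ over its subfield of $p_\iota$-th powers. By \ref{lemNorm} it is already generated by $y_{\iota,J}:=(y_{\iota,i})_{i\in J}$ whenever $J$ meets every block.
\item If $y_i$ and $y_j$ are isogenous in the field $L$, then $i$ and $j$ lie in the same block. The converse fails when the degrees of the isogenies are unbounded.
\end{enumerate}
\end{rem}

\section{The case of finite characteristic}

For a field $F$ of characteristic $p$ put $\widehat F:=\varprojlim_aF^\times/(F^\times)^{p^a}$. This is a torsion-free, $p$-adically separated $\Z_p$-module, which we write multiplicatively. For $g\in\widehat F$ we denote by $g^{(a)}\in F^\times$ a representative modulo $p^a$-th powers. The form $\dlog g:=\dlog g^{(1)}\in\Omega^1_F$ vanishes if and only if $g$ is a $p$-th power.

\begin{lemma}\label{lemAx}
Let $F\subseteq L$ be fields of characteristic $p$ with $[F:F^p]=p^e$, $[L:L^p]=p^w$ and $L=L^pF$. Assume that $C:=\bigcap_aL^{p^a}$ lies in $F$. Then the kernel $\Lambda$ of $\widehat F\to\widehat L$ has rank at most $e-w$.
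\end{lemma}

\begin{proof}
Call a field $E$ \emph{admissible} if $F^{p^h}\subseteq E\subseteq F$ for some $h$. Then $[E:E^p]=p^e$, and $C\subseteq E^p$ because $C$ is perfect. Let $\Lambda_E$ be the kernel of $\widehat E\to\widehat L$. Choose an admissible $E$ and $f_1,\dots,f_\rho\in\Lambda_E$ such that the forms $\dlog f_i$ are linearly independent over $E$, with $\rho\le e$ as large as possible. Put
\[
 E_a:=E^{p^a}\bigl(f_1^{(a)},\dots,f_\rho^{(a)}\bigr)\subseteq L^{p^a}.
\]
Complete representatives $f$ of the $f_i$ to a $p$-basis $(f,u)$ of $E$. Then $E_a$ is admissible with $p$-basis $(f,u^{p^a})$, and
\[
 E_{a+1}=E_a^p(f),\qquad [E:E_a]=p^{a(e-\rho)}.
\]

Let $g\in\Lambda_E$. We claim that $g^{(a)}\in E_a$ for all $a$. This is trivial for $a=0$. If it holds for $a$, then all $g^{(b)}$ with $b\ge a$ lie in $E_a$ and define an element of $\Lambda_{E_a}$. The same is true of the $f_i$. If $g^{(a+1)}$ did not lie in $E_{a+1}=E_a^p(f)$, these $\rho+1$ elements would have independent differentials in $\Omega^1_{E_a}$, against the choice of $\rho$.

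In particular $\dlog g=\sum_ic_i\dlog f_i$ with unique $c_i\in E$. Fix $a\ge1$, and let $\theta_i$ be the derivation $f_i^{(a)}\partial/\partial f_i^{(a)}$ of $E$ with respect to the $p$-basis $(f^{(a)},u)$. It preserves $E_a$, and $\theta_ig^{(a)}=c_ig^{(a)}$. So $c_i\in E_a\subseteq L^{p^a}$. As $a$ is arbitrary, $c_i\in C$, and hence $\theta_ic_i=0$. The identity $\theta_i^p=\theta_i$ now gives $c_i^p=c_i$.

Lift the $c_i\in\F_p$ to integers. Then $g\prod f_i^{-c_i}$ is a $p$-th power in $\widehat E$, and its root lies in $\Lambda_E$ because $\widehat L$ is torsion-free. Repeating this step shows that $f_1,\dots,f_\rho$ generate $\Lambda_E$ over $\Z_p$. The image of $\Lambda_E$ contains $\Lambda^{p^h}$, so $\Lambda$ has rank at most $\rho$.

Finally, for $a\ge h$ we have $EL^{p^a}\supseteq F^{p^h}L^{p^a}=L^{p^h}$. Therefore
\[
 p^{a(e-\rho)}=[E:E_a]\ \ge\ [EL^{p^a}:L^{p^a}]\ \ge\ p^{(a-h)w}.
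\]
Letting $a$ grow gives $\rho\le e-w$.
\end{proof}

\begin{defi}\label{defST}
Let $\mathcal E$ be an ordinary elliptic curve over a field $F_1$ of characteristic $p$, and let $F$ be a separable closure of $F_1$. The group $\Gal(F/F_1)$ acts on the Tate module of $\mathcal E[p^\infty]^{\text{\'et}}$ by a character $\chi$ with values in $\Z_p^\times$.

A generator $\tau$ of this module, together with Cartier duality, makes $\mathcal E[p^a]_F$ an extension of $\Z/p^a$ by $\mu_{p^a}$. The fibres over $\tau$ are $\mu_{p^a}$-torsors. They define the \emph{Serre--Tate class} $q\in\widehat F$.
\end{defi}

\begin{rem}\label{remST}
\begin{enumerate}
\item Replacing $\tau$ by $u\tau$ replaces $q$ by $q^{u^2}$. Hence $\Gal(F/F_1)$ acts on $q$ through $\chi^2$.
\item If $q=1$, then $j(\mathcal E)\in\bigcap_aF^{p^a}$. Indeed, $\mathcal E_F$ then has an \'etale subgroup $G$ of order $p^a$ for each $a$, and it is the $a$-th Frobenius twist of $\mathcal E_F/G$.
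\item If two curves have isomorphic $p^a$-torsion over a separably closed extension of $F$, then over that field their classes are powers of each other modulo $p^a$-th powers.
\end{enumerate}
\end{rem}

We need two classical theorems. The first is due to Igusa \cite{Ig}, \cite[Ch.~12]{KM}: if an ordinary elliptic curve over a discretely valued field of characteristic $p$ has good supersingular reduction, then $\chi$ has infinite image on inertia. The second is due to Zarhin and Mori \cite{Za}: over a finitely generated field of characteristic $p$, the rational $l$-adic Tate modules of abelian varieties ($l\ne p$) are semisimple, and they determine the isogeny class.

\begin{lemma}\label{lemChar}
Let $C$ be algebraically closed of characteristic $p$, and let $F_1/C$ be finitely generated. Let $\mathcal E_1,\mathcal E_2$ be elliptic curves over $F_1$ whose $j$-invariants do not lie in $C$. If $\chi_1^2=\chi_2^2$, then the $j$-invariants are isogenous.
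\end{lemma}

\begin{proof}
Choose a finitely generated field $k_0\subseteq C$ and a finitely generated regular extension $F_0/k_0$, linearly disjoint from $C$, such that $F_1=F_0C$ and both curves are defined over $F_0$. Then the character $\psi:=(\chi_1/\chi_2)^2$ of $\Gal(F_0^{\rm sep}/F_0)$ factors through $\Gal(k_0^{\rm sep}/k_0)$. We first show that it has finite order.

Let $v$ be a divisorial valuation of $F_0/k_0$ at which $j(\mathcal E_1)$ has a pole. After finite separable extensions of $F_0$ and $k_0$, both curves have good or split multiplicative reduction at $v$. The decomposition group $D$ of $v$ has open image in $\Gal(k_0^{\rm sep}/k_0)$, and the inertia group has trivial image. Since $\mathcal E_1$ is a Tate curve at $v$, we have $\chi_1|_D=1$. So $\psi|_D=\chi_2^{-2}|_D$. If $\mathcal E_2$ is also a Tate curve at $v$, then $\psi$ has finite order.

Suppose instead that $\mathcal E_2$ has good reduction $\bar{\mathcal E}$. As $\chi_2^2$ is trivial on inertia, $\bar{\mathcal E}$ is ordinary by Igusa's theorem. Choose normal models $B$, $X$, $\bar X$ of $k_0$, $F_0$ and the residue field of $v$, of finite type over $\F_p$, with dominant maps $X\to B\leftarrow\bar X$. Shrink them so that $X\to B$ is smooth and surjective and the three curves extend to ordinary elliptic curves. Then $\psi$ is unramified on $B$, because its pullback to $X$ is unramified.

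Take closed points $\xi\in X$ and $\bar\xi\in\bar X$ over the same point $b\in B$. The value of $\chi$ at a Frobenius element is the unit root of Frobenius of the fibre. So one positive power of $\psi(\mathrm{Frob}_b)$ equals $(\alpha_1/\alpha_2)^2$, where $\alpha_1,\alpha_2$ are the unit roots at $\xi$. Another positive power equals $\bar\alpha^{-2}$, where $\bar\alpha$ is the unit root at $\bar\xi$. The first of these algebraic numbers has complex absolute value $1$ and the second does not. This is a contradiction.

So $\psi$ has finite order, and after a finite extension of $F_0$ we have $\chi_1=\chi_2$. At every closed point of a suitable model the two fibres then have the same unit root, and hence the same trace of Frobenius. By Chebotarev's theorem and the theorem of Zarhin and Mori, the curves are isogenous.
\end{proof}

\begin{prop}\label{propFin}
In the situation of \ref{defUltra}, assume that the characteristic is finite. Let $J\subseteq\{1,\dots,r\}$ meet every block, and let the $y_i$, $i\in J$, be pairwise non-isogenous in $L$. Then $\td_CC(y_J)\ge|J|+w-m$.
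\end{prop}

\begin{proof}
Let $F\subseteq L$ be the separable closure of $F_1:=C(y_J)$, and put $e:=\td_CF$. Then $[F:F^p]=p^e$, and $L=L^pF$ by \ref{remUltra}(3). For $i\in J$ choose an elliptic curve $\mathcal E_i/F_1$ with $j$-invariant $y_i$, and let $q_i\in\widehat F$ be its class. By \ref{remST}(1),(2) and \ref{lemChar}, the $q_i$ are non-trivial eigenvectors of $\Gal(F/F_1)$ for distinct characters. So they are independent over $\Z_p$.

Let $i,j\in J$ lie in the same block. By \ref{lemNorm} the corresponding curves over $L_\iota$ are related by an isogeny of degree prime to $p$. By \L o\'s's theorem, $\mathcal E_i[p^a]\cong\mathcal E_j[p^a]$ over $L$ for every $a\in\mathbb N$. By \ref{remST}(3) and compactness of $\Z_p$, the image of $q_j$ in $\widehat L$ is a $\Z_p$-power of the image of $q_i$.

Hence the $q_i$ span a module of rank at most $m$ in $\widehat L$, and the kernel of $\widehat F\to\widehat L$ has rank at least $|J|-m$. Now \ref{lemAx} gives $|J|-m\le e-w$.
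\end{proof}

\section{The case of infinite characteristic}

The $j$-function satisfies the equation
\begin{equation}\label{eqJ}
 \frac{j'''}{j'}-\frac32\Bigl(\frac{j''}{j'}\Bigr)^2+R(j)\,j'^2=0,
 \qquad R(j):=\frac{j^2-1968j+2654208}{2j^2(j-1728)^2}.
\end{equation}

\begin{thm}[Pila--Tsimerman]\label{thmPT}
Let $M$ be a field of characteristic zero with commuting derivations $\partial_1,\dots,\partial_w$ and constant field $C'$. For $1\le i\le t$ let $z_i,j_i,j_i',j_i'',j_i'''\in M^\times$ satisfy \eqref{eqJ} and
\[
 \partial_\nu j_i=j_i'\,\partial_\nu z_i,\qquad
 \partial_\nu j_i'=j_i''\,\partial_\nu z_i,\qquad
 \partial_\nu j_i''=j_i'''\,\partial_\nu z_i\qquad\text{for all }\nu.
\]
If the $j_i$ lie outside $C'$ and are pairwise non-isogenous, then
\[
 \td_{C'}C'(z_i,j_i,j_i',j_i'':1\le i\le t)\ \ge\ 3t+\operatorname{rank}(\partial_\nu z_i).
\]
\end{thm}

\begin{proof}
This is \cite[Theorem 1.3]{PT}.
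\end{proof}

\begin{lemma}\label{lemSchwarz}
Let $a,b\in L$ be as in \ref{lemNorm}, with $p>3$. There are $u_1\in L^\times$ and $u_2,u_3\in L$ such that
\[
 \partial b=u_1\partial a,\qquad\partial u_1=u_2\partial a,\qquad\partial u_2=u_3\partial a
\]
for every derivation $\partial$ of $L$, and
\begin{equation}\label{eqSchwarz}
 \frac{u_3}{u_1}-\frac32\Bigl(\frac{u_2}{u_1}\Bigr)^2+R(b)\,u_1^2=R(a).
\end{equation}
\end{lemma}

\begin{proof}
Let $u_1,u_2,u_3$ be the values at $(a,b)$ of the first three derivatives of $Y$ with respect to $X$ on the curve $\Phi_\ell(X,Y)=0$, obtained by implicit differentiation. They are defined because $b$ is a simple root, and $u_1\ne0$ because $b\notin L^p$.

In characteristic zero, \eqref{eqSchwarz} holds on this curve by the chain rule for the Schwarzian derivative, since $j(z)$ and $j(\ell z)$ both satisfy \eqref{eqJ}. After clearing denominators, this says that a certain polynomial in $\Z[X,Y]$ is divisible by $\Phi_\ell$ over $\Q$. As $\Phi_\ell$ is monic in $Y$ up to sign, it is divisible over $\Z$. None of the denominators vanishes at $(a,b)$, so \eqref{eqSchwarz} follows.
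\end{proof}

\begin{prop}\label{propInf}
The statement of \ref{propFin} also holds in infinite characteristic.
\end{prop}

\begin{proof}
The partial derivatives with respect to $p_\iota$-bases of the $L_\iota$ give commuting derivations $\partial_1,\dots,\partial_w$ of $L$ with constant field $C$. By \ref{remUltra}(3) the matrix $(\partial_\nu y_i)_{i\in J}$ has rank $w$.

Choose one index $a\in J$ in each block. For each of them adjoin three indeterminates $z_a,y_a',y_a''$ to $L$, and define $y_a'''$ by \eqref{eqJ}. Call the resulting field $M$, and extend the derivations by
\[
 \partial_\nu z_a:=\partial_\nu y_a/y_a',\qquad
 \partial_\nu y_a':=y_a''\,\partial_\nu z_a,\qquad
 \partial_\nu y_a'':=y_a'''\,\partial_\nu z_a.
\]
On $\Q(y_a,z_a,y_a',y_a'')$ each $\partial_\nu$ is $\partial_\nu y_a$ times one fixed derivation, which sends $y_a$ to $1$. It follows that the extended derivations still commute. Let $C'\supseteq C$ be their constant field.

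Let $i\in J$ lie in the block of $a$. Apply \ref{lemSchwarz} to $y_{\iota,a}$ and $y_{\iota,i}$, and pass to the ultraproduct to get $u_1,u_2,u_3\in L$. Put $z_i:=z_a$ and
\[
 y_i':=u_1y_a',\qquad y_i'':=u_2y_a'^2+u_1y_a'',\qquad
 y_i''':=u_3y_a'^3+3u_2y_a'y_a''+u_1y_a'''.
\]
These elements are non-zero, because $u_1\neq0$ and $y_a',y_a''$ are indeterminates. They satisfy the differential relations of \ref{thmPT}, and they satisfy \eqref{eqJ} by \eqref{eqSchwarz} and the chain rule. Only $m$ of the $z_i$ are distinct, so \ref{thmPT} gives
\[
 m+\td_{C'}C'(y_J)+2|J|\ \ge\ 3|J|+w.
\]
Since $\td_CC(y_J)\ge\td_{C'}C'(y_J)$, we are done.
\end{proof}

\begin{thm}\label{thmTrans}
In the situation of \ref{defUltra}, let $J\subseteq\{1,\dots,r\}$ be such that the $y_i$, $i\in J$, are pairwise non-isogenous in $L$. Then
\[
 \td_CC(y_J)\ \ge\ |J|+w-m.
\]
\end{thm}

\begin{proof}
Adding an index from a block that $J$ does not meet preserves the hypothesis, by \ref{remUltra}(4), and it does not decrease $|J|-\td_CC(y_J)$. So we may assume that $J$ meets every block, and apply \ref{propFin} or \ref{propInf}.
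\end{proof}

\section{Relating transcendence degree and dimension}

We keep the notation of \ref{defUltra}.

\begin{defi}
A finitely generated subgroup $S\subseteq\Zs$ is \emph{sparse} if $p^s$ is infinite for every positive $s\in S$. In infinite characteristic this is automatic. If $S$ is sparse, then $\sigma^s(L)\subseteq C$ for all positive $s\in S$, and the numbers $p^s$, $s\in S$, are linearly independent over $\Q$.

An \emph{$S$-polynomial} in $Y_1,\dots,Y_r$ is a polynomial over $K$ in the symbols $\sigma^sY_i$, $s\in S$. A tuple $b$ is \emph{$S$-independent} if no non-zero $S$-polynomial vanishes at $b$. An element $u$ is \emph{$S$-algebraic over $b$} if its translates $\sigma^su$, $s\in S$, are algebraically dependent over $K(\sigma^sb:s\in S)$.
\end{defi}

An $S$-polynomial is represented by a family of expressions over the fields $K_\iota$. A suitable $p_\iota$-power of each is an ordinary polynomial. So it imposes one equation on $\A^r_{K_\iota}$, of a degree that may be unbounded in $\iota$.

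\begin{lemma}\label{lemAlg}
The value of an $S$-polynomial at elements that are $S$-algebraic over $b$ is again $S$-algebraic over $b$.
\end{lemma}

\begin{proof}
Identify $S$ with some $\Z^t$, and let $Q$ run through boxes of growing side length. Let $d_Q(u)$ be the transcendence degree of $(\sigma^su)_{s\in Q}$ over the field generated by $K$ and the translates of $b$. If $u$ is not $S$-algebraic over $b$, then $d_Q(u)=|Q|$.

If it is, take a minimal dependent set of translates and consider its least member in the order of $\Zs$. This shows that every $\sigma^su$ is algebraic over the base field and the $\sigma^{s'}u$ with $s'>s$ at bounded distance from $s$ in $\Z^t$. By descending induction only the translates near the boundary of $Q$ contribute, so $d_Q(u)=o(|Q|)$. This property is inherited by translates, sums and products.
\end{proof}

\begin{prop}\label{propDim}
Let $S$ be sparse, and let $f_1,\dots,f_t$ be $S$-polynomials that vanish at $y$. For almost all $\iota$ there is a subvariety $Y_\iota\subseteq\A^r_{K_\iota}$ which contains the point $y_\iota$, on which $f_1,\dots,f_t$ vanish, and which satisfies
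\[
 \dim Y_\iota\ \ge\ \td_CC(y).
\]
\end{prop}

\begin{proof}
Choose a transcendence basis $b_0$ of $C(y)/C$ among the $y_i$. It is $S$-independent: the tuple $\sigma^sb_0$ is algebraically independent over $\sigma^s(C)$, and this field contains $K$ and all $\sigma^{s'}b_0$ with $s'>s$. Enlarge $b_0$ to a maximal $S$-independent subtuple $b$ of $y$. For each remaining coordinate $y_i$ choose a non-zero $S$-polynomial $P_i$ with $P_i(b,y_i)=0$.

These are $r-|b|$ equations. Let $Y_\iota$ be an irreducible component of their zero set that contains $y_\iota$. By Krull's theorem, $\dim Y_\iota\ge|b|\ge\td_CC(y)$. We show that the $f_j$ vanish on $Y_\iota$.

Let $y'_\iota$ be the generic point of $Y_\iota$. Choose a valuation $v_\iota$ of an algebraic closure of $K_\iota(Y_\iota)$ whose ring dominates the local ring of $Y_\iota$ at $y_\iota$. The ultraproduct $v$ satisfies $v(\sigma^su)=p^sv(u)$. For every $S$-polynomial $g$ we have $v(g(y'))\ge0$, with equality if and only if $g(y)\ne0$.

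Let $b'$ be the subtuple of $y'$ corresponding to $b$. Every non-zero $S$-polynomial $c$ satisfies $c(b)\neq0$, hence $v(c(b'))=0$. So $b'$ is $S$-independent, and the equations $P_i=0$ show that all coordinates of $y'$ are $S$-algebraic over $b'$. By \ref{lemAlg} the same is true of $u:=f_j(y')$. Thus there is a non-empty finite relation
\[
 \sum_\mu c_\mu(b')\prod_{s\in S}(\sigma^su)^{\mu_s}=0
\]
with non-zero $S$-polynomials $c_\mu$ and distinct exponent vectors $\mu$.

We have $v(u)>0$ because $f_j(y)=0$. If $u\ne0$, the term indexed by $\mu$ has valuation $\bigl(\sum_s\mu_sp^s\bigr)v(u)$. These values are pairwise distinct, since $S$ is sparse, so the sum cannot vanish. Hence $u=0$.
\end{proof}

\section{Optimal subvarieties}

\begin{thm}\label{thmGeo}
For all $n$ and $D$ there is an $N$ with the following property. Let $K$ be an algebraically closed field of any positive characteristic, and let $V\subseteq\A^n_K$ be defined by polynomials of degree at most $D$. Then every $K$-optimal subvariety of $V$ has $K$-level at most $N$.
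\end{thm}

\begin{proof}
Otherwise there are, for each $\iota\in\mathbb N$, a field $K_\iota$, a set $V_\iota$ as in the statement, and a $K_\iota$-optimal $W_\iota\subseteq V_\iota$ which does not have level at most $\iota$. Apply Section 3 with a non-principal ultrafilter.

Let $m'$ be the number of isogeny classes among $y_1,\dots,y_r$ in the field $L$. A relation $\Phi_\ell(y_i,y_j)=0$ implies $\Phi_\ell(\sigma^{s_j-s_i}x_i,x_j)=0$. By the assumption on the levels, some block therefore contains two indices whose coordinates are not isogenous in $L$. So $m'>m$. Applying \ref{thmTrans} to a set of representatives of the $m'$ classes gives
\[
 \td_CC(y)\ \ge\ w+m'-m\ >\ w.
\]

Choose a sparse group $S$ as follows. In infinite characteristic let it be generated by the $s_i$. In finite characteristic the group $\Zs/\Z$ is torsion-free, so the subgroup generated by the classes of the $s_i$ is free, and we let $S\subseteq\Zs$ be a lift of it.

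The $V_\iota$ are defined by boundedly many polynomials of bounded degree. Their ultraproducts are finitely many polynomials over $K$. In these, substitute $\sigma^{s_i}Y_i$ for the $i$-th variable if $i\le r$, and the constant $x_i\in K$ if $i>r$. In finite characteristic, raise the results to a sufficiently large finite power of $p$. We obtain $S$-polynomials that vanish at $y$. For each pair $y_i,y_j$ that is isogenous in $L$, add a polynomial $\Phi_\ell(Y_i,Y_j)$ that vanishes at $y$.

Let $Y_\iota$ be given by \ref{propDim} for this finite set, and let $W'_\iota$ be its image under
\[
 (Y_1,\dots,Y_r)\longmapsto\bigl(Y_1^{p_\iota^{s_{\iota,1}}},\dots,Y_r^{p_\iota^{s_{\iota,r}}},x_{\iota,r+1},\dots,x_{\iota,n}\bigr).
\]
This map is a homeomorphism onto a closed subset. For almost all $\iota$ we get a subvariety with
\[
 W_\iota\subsetneq W'_\iota\subseteq V_\iota,\qquad
 \dim W'_\iota\ge w+m'-m,\qquad m_{K_\iota}(W'_\iota)\le m'.
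\]
Its defect is at most $m-w$, which is the defect of $W_\iota$. This contradicts optimality.
\end{proof}

\begin{thm}\label{thmZP}
Let $K$ be algebraically closed of characteristic $p$, and let $V\subseteq\A^n_K$ be a subvariety. There is an $N$ such that every $\Fb$-optimal subvariety of $V$ has $\Fb$-level at most $N$.
\end{thm}

\begin{proof}
Put $k:=\Fb$. Choose a finite tuple $b$ in $K$ such that $V$ is defined over $k(b)$. Let $B$ be the locus of $b$ over $k$, and put $\beta:=\dim B$. Let $\mathcal V\subseteq\A^n_k\times B$ be the closure of $V$, so that its fibre over $b$ is $V$. By generic flatness, $\mathcal V$ is a finite disjoint union of irreducible locally closed sets $\mathcal Y$, each flat over the closure $Z_{\mathcal Y}$ of its image in $\A^n_k$. Let $N$ be a bound from \ref{thmGeo} that is valid for all the $Z_{\mathcal Y}$.

Let $W\subseteq V$ be $k$-optimal with generic point $x$, and let $\mathcal Y$ contain $(x,b)$. Let $W_0\subseteq Z_{\mathcal Y}$ be the locus of $x$ over $k$. Then $W_0$ and $W$ have the same $m_k$ and the same $k$-level. So it suffices to show that $W_0$ is $k$-optimal in $Z_{\mathcal Y}$. Note that the relative dimension $j$ of $\mathcal Y\to Z_{\mathcal Y}$ satisfies
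\[
 j\ \ge\ \td_{k(x)}k(x,b)\ \ge\ \beta+\dim W-\dim W_0 .
\]

Suppose that $W_0\subsetneq W_0'\subseteq Z_{\mathcal Y}$ and $\delta_k(W_0')\le\delta_k(W_0)$. By flatness the preimage of $W_0'$ in $\mathcal Y$ has a component of dimension $\dim W_0'+j$ through $(x,b)$. It dominates $B$, so the fibre of its closure over $b$ has pure dimension $\dim W_0'+j-\beta$. Let $W'\subseteq V$ be a component of this fibre that contains $W$. Then
\[
 \dim W'-\dim W\ \ge\ \dim W_0'-\dim W_0\ >\ 0.
\]
Moreover $W'$ lies in the base change of $W_0'$ to $K$, so $m_k(W')\le m_k(W_0')$. Hence $\delta_k(W')\le\delta_k(W)$, a contradiction.
\end{proof}

\begin{cor}\label{corZP}
With $V$ and $N$ as in \ref{thmZP}, every maximal $\Fb$-atypical subvariety $W$ is an irreducible component of a subset of $V$ defined by equations $x_i=c$ with $c\in\Fb$ and $\Phi_\ell(x_i^{p^a},x_j)=0$ with $\ell\le N$ and $a\ge0$.
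\end{cor}

\begin{proof}
The subvariety $W$ is $\Fb$-optimal. Take all equations of this form that hold on $W$, and let $W'\supseteq W$ be a component of their zero set in $V$. By \ref{thmZP} we have $m_{\Fb}(W')\le m_{\Fb}(W)$. Optimality forces $W'=W$.
\end{proof}

\section{Non-density and unlikely intersections on curves}

\begin{thm}\label{thmDense}
Let $K_0$ be algebraically closed of characteristic $p$, and let $V\subseteq\A^n_{K_0}$ be a subvariety of dimension $d\ge2$ on which any $d$ coordinates are algebraically independent over $K_0$. Then the union of the $K_0$-atypical subvarieties of positive dimension is not Zariski dense in $V$.
\end{thm}

\begin{proof}
Suppose it is dense. Then the set of these subvarieties carries an ultrafilter such that, for every proper closed subset of $V$, almost none of them lies in it. Apply Section 3 with $K_\iota=K_0$. The characteristic is finite, $x$ is a generic point of $V$ over $K_0$, and $r\ge1$.

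Put $s:=\min s_i$, and let $J$ be the set of $i\le r$ for which $s_i-s$ is finite. The algebraically closed field $\sigma^s(C)$ contains $K_0$, and it contains $x_i$ exactly when $i\notin J$. As $J$ is non-empty, fewer than $d$ indices lie outside $J$. The corresponding coordinates are therefore algebraically independent over $K_0$, and
\[
 \td_CC(y_J)=\td_{\sigma^s(C)}\sigma^s(C)(x_J)\ \le\ d-(n-|J|).
\]

For distinct $i,j\in J$, an isogeny between $y_i$ and $y_j$ would make $x_i$ and $x_j$ algebraically dependent, since $s_i-s_j$ is finite. This is excluded because $d\ge2$. So \ref{thmTrans} applies and gives $m-w\ge n-d$. This contradicts the assumption that the $W_\iota$ are atypical.
\end{proof}

\begin{cor}\label{corCurve}
Let $K$ be algebraically closed of characteristic $p$, and let $X\subseteq\A^n_K$ be an irreducible curve on which no coordinate is constant. The following are equivalent:
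\begin{enumerate}
\item Only finitely many points $P\in X(K)$ lie on special subvarieties of codimension at least two, that is, satisfy $m_{\Fb}(P)\le n-2$.
\item No projection of $X$ to two coordinates has its closure defined over $\Fb$.
\end{enumerate}
\end{cor}

\begin{proof}
Put $k:=\Fb$. A plane projection that is defined over $k$ has infinitely many $k$-points, and almost all of them lift to $X$. So (1) implies (2).

Assume (2), and suppose that there are infinitely many points $P$. At each of them one of the following occurs: two coordinates lie in $k$; one lies in $k$ and two others are isogenous; three are isogenous; or there are two disjoint isogenous pairs. Infinitely many $P$ show the same pattern. Projecting to the coordinates involved, we may assume $n\le4$, with $n=4$ only in the last case.

Let $Z\subseteq\A^n_k$ be the smallest subvariety over $k$ containing $X$, and put $d:=\dim Z$. By (2), any two coordinates are algebraically independent on $Z$. Spread $X$ out to $\mathcal X\subseteq\A^n_k\times B$ as in the proof of \ref{thmZP}. The fibres of $\mathcal X\to Z$ over a dense open subset have dimension $\beta+1-d$, and this open subset contains almost all $P$. For such $P$, the locus $W_P$ of $P$ over $k$ has dimension at least $d-1\ge1$. Therefore
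\[
 \delta_k(W_P)\le(n-2)-(d-1)<n-d,
\]
so $W_P$ is atypical in $Z$. The $W_P$ are dense in $Z$, since the points $P$ are dense in $X$.

By \ref{thmDense}, some $d$ coordinates must be dependent on $Z$, so $d\ge3$. On the other hand $d-1\le\dim W_P\le n-2\le2$. Hence $d=3$, $n=4$ and $\dim W_P=2$. The three dependent coordinates consist of one of the isogenous pairs, say $x_1,x_2$, and a member $x_3$ of the other pair. The projection of $W_P$ to these coordinates has as its closure the product of a plane curve with $\A^1$. This surface lies in the closure of the projection of $Z$, which is an irreducible surface, so the two coincide. Then $x_1$ and $x_2$ are dependent on $Z$, a contradiction.
\end{proof}

\begin{thebibliography}{Ko2}

\bibitem[Ax]{Ax} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971), 252--268.

\bibitem[ER]{ER} B.~Edixhoven and R.~Richard, \emph{A mod $p$ variant of the Andr\'e--Oort conjecture}, Rend. Circ. Mat. Palermo (2), doi:10.1007/s12215-018-00392-y.

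\bibitem[HP]{HP} P.~Habegger and J.~Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 813--858.

\bibitem[Ig]{Ig} J.~Igusa, \emph{On the algebraic theory of elliptic modular functions}, J. Math. Soc. Japan 20 (1968), 96--106.

\bibitem[Ji]{Ji} R.~Jiang, \emph{$p$-adic monodromy and mod $p$ unlikely intersections, I}, arXiv:2308.06854.

\bibitem[KM]{KM} N.~Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies 108, Princeton, 1985.

\bibitem[Ko1]{Ko1} P.~Kowalski, \emph{Ax--Schanuel condition in arbitrary characteristic}, J. Inst. Math. Jussieu 18 (2019), 1157--1213.

\bibitem[Ko2]{Ko2} P.~Kowalski, \emph{From Ax--Schanuel to green fields in positive characteristic}, arXiv:2612.38613.

\bibitem[LS]{LS} Y.~H.~J.~Lam and A.~N.~Shankar, \emph{A characteristic $p$ analogue of the Andr\'e--Pink--Zannier conjecture}, arXiv:2505.12521.

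\bibitem[Ma]{Ma} D.~Masser, \emph{Unlikely intersections for curves in multiplicative groups over positive characteristic}, Q. J. Math. 65 (2014), 505--515.

\bibitem[Pap]{Pap} G.~Papas, \emph{The Zilber--Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180.

\bibitem[PT]{PT} J.~Pila and J.~Tsimerman, \emph{Ax--Schanuel for the $j$-function}, Duke Math. J. 165 (2016), 2587--2605; arXiv:1412.8255.

\bibitem[Za]{Za} Yu.~G.~Zarhin, \emph{Abelian varieties over fields of finite characteristic}, Cent. Eur. J. Math. 12 (2014), 659--674.

\end{thebibliography}

\end{document}
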